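\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\OO{\mathcal O}
\newcommand\ida{\mathfrak a}
\newcommand\idl{\mathfrak l}
\newcommand\idp{\mathfrak p}
\newcommand\Nm{\mathrm{Nm}}
\newcommand\Li{\mathrm{Li}}

\begin{document}

\title[Representations by binary quadratic forms]{On the complexity of representations by binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that deciding whether $x^2-dy^2=n$ has an integral solution, for a non-square $d$ of either sign, is NP-complete under zero-error randomized reductions, even if the factorization of $n$ is given. This answers the question of L. Adleman and K. McCurley on the hardness, under randomized reductions, of binary quadratic equations of non-square discriminant. In the second part of this work we show that the existence of a solution in relatively prime integers is NP-complete under deterministic reductions. Both results are unconditional.
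\end{abstract}

\maketitle

\section{Introduction}

Let $d$ be an integer that is not a square, and let $n$ be a positive integer, both written in binary. The representation problem asks whether the equation
\begin{equation}\label{pell}
x^2-dy^2=n
\end{equation}
has a solution in integers. Algorithms for it go back to Lagrange and Gauss. Although the least solution can have exponentially many digits, J. Lagarias proved that the solvability in integers of any quadratic equation in two unknowns is in NP \cite[Thm. 1.2]{Lag}. As for lower bounds, K. Manders and L. Adleman showed that the solvability of $ax^2+by=c$ in \emph{non-negative} integers is NP-complete \cite{MA}. Their proof depends on the sign condition, without which the equation is just a quadratic congruence. The same authors proved completeness results, under non-deterministic or randomized reductions, for the equations $axy+y=c$ \cite{AM77} and $x^2-a^2y^2=c$ \cite{AM79}.

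In all of these examples the quadratic part factors over $\Q$. In their list of open problems in number theoretic complexity \cite{AMc}, L. Adleman and K. McCurley asked whether the solvability in integers of binary quadratic equations of \emph{non-square} discriminant is NP-hard, and whether it is so with respect to randomized reductions. The results we know of for such equations are upper bounds. The solvability of $x^2-dy^2=-1$ is in $\mathrm{NP}\cap\mathrm{coNP}$ \cite{Lag80}. S. Hallgren solved Pell's equation, and the principal ideal problem in real quadratic fields, in quantum polynomial time \cite{Hal}. For definite forms, M. Mamah reduced the representation of a factored integer to a subset sum problem \cite{Mam}. Here we give a reduction in the opposite direction, which answers the second question of Adleman and McCurley.

By a Las Vegas reduction we mean a probabilistic algorithm that runs in expected polynomial time, and whose output \emph{always} has the same answer as its input.

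\begin{theorem}\label{t1}
The solvability of \eqref{pell} in integers is NP-complete under Las Vegas reductions. This remains true if $n$ is odd, square free, and given together with its prime factors, while $d$ is restricted to any one of the following families:
\begin{enumerate}
\item $d=t^2+1$, where $t$ is a positive integer.
\item $d=-q$, where $q\equiv7\pmod 8$ is a prime.
\item $d=-9^e$, where $e$ is a positive integer.
\end{enumerate}
\end{theorem}

In case (1) the fundamental unit of $\Z[\sqrt d]$ is $t+\sqrt d$, so the difficulty comes neither from factoring $n$ nor from the size of the solutions. In case (2), every algebraic integer of odd norm in $\Q(\sqrt{-q})$ belongs to $\Z[\sqrt{-q}]$. It is therefore just as hard to recognize the norms of algebraic integers in a quadratic field of prime discriminant.

\begin{cor}\label{c1}
The problems in Theorem \ref{t1} are not in $\mathrm{coNP}$ unless $\mathrm{NP}=\mathrm{coNP}$, and they are not in $\mathrm{BQP}$ unless $\mathrm{NP}\subseteq\mathrm{BQP}$. If some language decidable in time $2^{O(s)}$ requires circuits of size $2^{\Omega(s)}$ on inputs of length $s$, then they are NP-complete under deterministic reductions.
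\end{cor}

The last statement answers the first question of Adleman and McCurley under the usual derandomization hypothesis. We have not been able to remove this hypothesis, since our reduction must find large primes. We can do so for proper representations, that is, for solutions with $\gcd(x,y)=1$.

\begin{theorem}\label{t2}
Deciding whether \eqref{pell}, with $d>0$, has a solution in relatively prime integers is NP-complete under deterministic polynomial time many-one reductions.
\end{theorem}

Case (3) of Theorem \ref{t1} has a consequence for isogenies. Let $\Phi_n$ denote the classical modular polynomial of level $n$.

\begin{theorem}\label{t3}
The following problem is NP-hard under Las Vegas reductions: given a prime $q$, the invariant $j\in\F_q$ of an ordinary elliptic curve, and a factored square free integer $n$ prime to $q$, decide whether $\Phi_n(j,j)=0$.
\end{theorem}

For Theorem \ref{t1} we encode a satisfiability problem in the class group of $\Z[\sqrt d]$. We never compute this group, since a size argument excludes short relations among small prime ideals (\S2). The variables are carried by large primes that the reduction finds by guessing, a device modeled on \cite{AM77,AM79}. The supply of primes comes from a theorem of J. Thorner and A. Zaman \cite{TZ}, once $d$ is chosen so as to avoid exceptional zeros (\S3). The proof of Theorem \ref{t2} uses only small primes. There the information is carried by the exponent of a unit, and a cross ratio lets us forbid one residue class of exponents at each prime dividing the conductor (\S4, \S5).

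\section{Signed products in the class group}

Let $K=\Q(\sqrt d)$ and $\OO=\Z[\sqrt d]$. We write $\alpha\mapsto\bar\alpha$ for the conjugation and $\Nm$ for the norm. Let $C$ be the group of invertible fractional $\OO$-ideals, modulo the principal ideals having a generator of positive norm. This is Gauss's group of classes of primitive forms of discriminant $4d$, positive definite if $d<0$. Ideals prime to $2d$ are invertible and factor uniquely into prime ideals. We call a prime $p$ split if $p\nmid 2d$ and $d$ is a square modulo $p$. In this case $p\OO=\idp\bar\idp$, where $\idp\neq\bar\idp$ and $[\bar\idp]=[\idp]^{-1}$.

We use Legendre's criterion twice, in the following form \cite[\S7.8]{NZM}: if $D>0$ is not a square, and if $x$ and $y$ are relatively prime positive integers with $|x^2-Dy^2|<\sqrt D$, then $x/y$ is a convergent of the continued fraction of $\sqrt D$.

We say that $(d;\ell_1,\dots,\ell_m)$ is \emph{admissible} if the following conditions hold:
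\begin{enumerate}
\item Either $d<0$, or $d=t^2+1$ for a positive integer $t$.
\item The numbers $\ell_1,\dots,\ell_m$ are distinct split primes.
\item Their product $P$ satisfies $P^8<|d|$.
\end{enumerate}
In this case we fix an integer $b$ with $0\le b<P$ and $b^2\equiv d\pmod P$. For each positive divisor $a$ of $P$ we set
$$\ida(a)=\{u+v\sqrt d\in\OO\mid u\equiv bv\ (\mathrm{mod}\ a)\}.$$
This is an ideal of norm $a$. It is the product of the prime ideals $\idl_\nu=\ida(\ell_\nu)$ for which $\ell_\nu$ divides $a$.

\begin{lemma}\label{indep}
Let $(d;\ell_1,\dots,\ell_m)$ be admissible. If $\prod_\nu[\idl_\nu]^{c_\nu}=1$ for integers $c_\nu$ with $|c_\nu|\le4$, then every $c_\nu$ is zero.
\end{lemma}

\begin{proof}
The integral ideal $\prod_{c_\nu>0}\idl_\nu^{c_\nu}\prod_{c_\nu<0}\bar\idl_\nu^{\,-c_\nu}$ has a generator $x+y\sqrt d$ of norm
$$N=\prod_\nu\ell_\nu^{|c_\nu|}\le P^4<\sqrt{|d|}.$$
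No rational prime divides this ideal, whence $\gcd(x,y)=1$. We must show that $N=1$, which is clear if $y=0$. If $d<0$, then $y=0$ because $N<|d|$. If $d=t^2+1$ and $y\neq0$, then $|x|/|y|$ is a convergent of $\sqrt d=[t;2t,2t,\dots]$. These convergents correspond to the powers of the unit $t+\sqrt d$, so again $N=1$.
\end{proof}

An instance of positive one-in-three satisfiability is a list $T_1,\dots,T_m$ of three-element subsets of $\{1,\dots,k\}$. A solution is a subset of $\{1,\dots,k\}$ meeting every $T_\nu$ in exactly one element. The existence of a solution is an NP-complete problem \cite{Sch}. We can assume that every index occurs in some triple, so that $k\le3m$. Repeating triples if needed, we can also assume that $m$ exceeds any given constant.

Set $T'_\nu=T_\nu\cup\{0\}$, and consider the system
\begin{equation}\label{signs}
\sum_{i\in T'_\nu}\sigma_i=0\quad(\nu=1,\dots,m),\qquad \sigma_0,\dots,\sigma_k\in\{1,-1\}.
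\end{equation}
It is invariant under a global change of sign. When $\sigma_0=1$, it says that each $T_\nu$ contains exactly one index $i$ with $\sigma_i=1$. Hence the instance is solvable if and only if \eqref{signs} is. For $0\le i\le k$, let $a_i$ be the product of the primes $\ell_\nu$ for which $i\in T'_\nu$.

\begin{proposition}\label{encode}
Let $(d;\ell_1,\dots,\ell_m)$ be admissible. Let $p_0,\dots,p_k$ be distinct split primes such that $p_i$ is the norm of an ideal $\idp_i$ in the class $[\ida(a_i)]^{-1}$, and set $n=p_0\cdots p_k$. Then \eqref{pell} is solvable in integers if and only if \eqref{signs} is solvable.
\end{proposition}

\begin{proof}
Equation \eqref{pell} is solvable if and only if some integral ideal of norm $n$ is trivial in $C$. The ideals of norm $n$ are the products containing, for each $i$, one of the factors $\bar\idp_i$ or $\idp_i$. Record these two choices as $\sigma_i=1$ and $\sigma_i=-1$, respectively. The class of the product is
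$$\prod_i[\ida(a_i)]^{\sigma_i}=\prod_\nu[\idl_\nu]^{c_\nu},\qquad c_\nu=\sum_{i\in T'_\nu}\sigma_i.$$
Since $|c_\nu|\le4$, the result follows from Lemma \ref{indep}.
\end{proof}

\section{Primes in a prescribed class}

All implied constants in this section are absolute. By the theorem of Landau and Page \cite[Ch. 14]{Dav}, there is a constant $c_0\in(0,1)$ with the following property: for every $Z\ge3$, at most one real primitive Dirichlet character of conductor at most $Z$ has an $L$-function vanishing in the interval $(1-c_0/\log Z,1)$. We call it the $Z$-exceptional character. A fixed character is not $Z$-exceptional for large $Z$, as its $L$-function has no zeros near $1$.

We say that $d$ is \emph{good} if no real primitive character of conductor dividing $4d$ has an $L$-function vanishing in the interval $\big(1-c_0/(2\log|d|),1\big)$. Note that if $4|d|\le Z\le d^2$ and $d$ is not good, then the $Z$-exceptional character exists and its conductor divides $4d$.

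\begin{lemma}\label{count}
There is an integer $A\ge4$ with the following property. If $d$ is good, $|d|$ is large enough, and $B=|d|^A$, then for every $g\in C$ the number of split primes $p\le B$ that are norms of ideals in $g$ is
$$\gg\frac{B}{\sqrt{|d|}\,\log^2|d|}.$$
\end{lemma}

\begin{proof}
We need the following case of \cite[Thm. 1.4]{TZ}. Let $H$ be an abelian extension of the quadratic field $K$, with Galois group $G$. Let $d_K$ be the discriminant of $K$, let $\mathcal Q$ be the largest norm of the conductor of a character of $G$, and set $R=4|d_K|\mathcal Q$. There are absolute constants $c_1,c_2>0$ such that, for $B\ge R^{c_1}$, the number of unramified primes of $K$ with norm at most $B$ and Artin symbol $g$ is
$$\frac{\Li(B)-\chi(g)\Li(B^\beta)}{|G|}\left(1+O\Big(e^{-c_2\log B/\log R}+e^{-\sqrt{(c_2\log B)/2}}\Big)\right).$$
Here $\beta$ is the possible Landau--Siegel zero of the Hecke $L$-function of a real character $\chi$ of $G$, and the term containing it is omitted if there is no such zero.

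Take for $H$ the narrow ring class field of $\OO$, so that $G\cong C$. If $4d=f^2d_K$, then $\mathcal Q\le f^2$ and $R\le16|d|$. When $A$ and $|d|$ are large, the formula applies and its last factor is at least $1/2$.

The real characters of $C$ are the genus characters. Therefore $L(s,\chi)$ is the product of the $L$-functions of two real primitive Dirichlet characters, possibly trivial, whose conductors divide $4d$. Since $d$ is good, we have $B^\beta\le Be^{-c_0A/2}\le B/2$ for large $A$. The numerator in the formula is then $\gg B/\log B$, while $|C|\ll\sqrt{|d|}\log|d|$ by the class number formula. Finally, we discard the $O(\sqrt B+\log|d|)$ primes of $K$ that have degree two or divide $2d$, and we note that at most two primes of $K$ have the same norm.
\end{proof}

\begin{lemma}\label{sample}
There is a probabilistic algorithm with the following properties. Its input is an admissible tuple, the integer $b$, a positive divisor $a$ of $P$, and a list of at most $\log|d|$ primes not exceeding $|d|^A$. If it stops, its output is a split prime $p\le|d|^A$, not in the list, that is the norm of an ideal in the class $[\ida(a)]^{-1}$. If $d$ is good and $|d|$ is large enough, its expected running time is polynomial in $\log|d|$.
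\end{lemma}

\begin{proof}
A prime $p\nmid2d$ is the norm of an ideal in $[\ida(a)]^{-1}$ if and only if $ap=\Nm(\alpha)$ for some $\alpha=u+v\sqrt d\in\ida(a)$, and such a prime is split. We claim that, for $p\le B=|d|^A$, the element $\alpha$ can be chosen in one of $O(\log|d|)$ explicit regions, independent of $p$, of the following kind. The integer $v$ runs over an interval with at most $V$ elements, for each $v$ the integer $u$ runs over an arithmetic progression with at most $U$ terms, and $UV\ll B/\sqrt{|d|}$.

If $d<0$, one region suffices. In fact, we have $|v|\le\sqrt{aB/|d|}$, $|u|\le\sqrt{aB}$, and $u\equiv bv\pmod a$, so we can take $V\ll\sqrt{aB/|d|}$ and $U\ll\sqrt{B/a}$.

If $d=t^2+1$, the unit $\eta=(t+\sqrt d)^2<4d$ has norm $1$. Multiplying $\alpha$ by a sign and a power of $\eta$, we can assume that $2^{i-1}a\le\alpha<2^ia$ for an integer $i$ with $2\le2^i<8d$. Then $0<\bar\alpha=ap/\alpha\le2^{1-i}B$. Also $\alpha\le2^{1-i}B$, because $4^ia<64d^3\le B$. From $2v\sqrt d=\alpha-\bar\alpha$ we obtain $|v|\le2^{-i}B/\sqrt d$. For each $v$, the conditions $0<u+v\sqrt d<2^ia$ and $u\equiv bv\pmod a$ leave at most $2^i$ values of $u$. This proves the claim.

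In one trial, the algorithm chooses at random a region, then $v$, and then $u$, each choice being uniform up to a bounded factor. It tests whether $(u^2-dv^2)/a$ is a prime $p\le B$ that neither divides $2d$ nor belongs to the list. The test is deterministic and takes polynomial time \cite{AKS}. Every suitable prime is found with probability $\gg\sqrt{|d|}/(B\log|d|)$. By Lemma \ref{count}, if $d$ is good and $|d|$ is large, a trial succeeds with probability $\gg(\log|d|)^{-3}$. The algorithm repeats trials until one succeeds.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem \ref{t1}.}
Membership in NP is \cite[Thm. 1.2]{Lag}. Consider an instance of positive one-in-three satisfiability with $m$ triples, where $m$ is large. Given an admissible tuple, we apply Lemma \ref{sample} to $a_0,\dots,a_k$, excluding each time the primes already found. This is allowed, as $k+1\le3m+1\le\log|d|$. By Proposition \ref{encode}, whenever this procedure stops it gives an equivalent equation \eqref{pell}, in which $n$ is odd, square free and factored. This holds whether $d$ is good or not.

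It suffices, therefore, to produce in polynomial time an admissible tuple with $d$ good, with probability bounded away from zero, and with $\log|d|$ and every $\ell_\nu$ bounded by a polynomial in $m$. Indeed, admissibility can be checked, and $b$ is found by exhaustive search modulo each $\ell_\nu$. We interrupt the procedure at twice the polynomial bound for its expected time that holds for good $d$, and start again if it has not finished. Every round then succeeds with probability bounded away from zero.

In case (1), let $\ell_1,\dots,\ell_m$ be the first $m$ odd primes, let $t=2P^4$, and set $d'=t^2+1$ and $d''=(2t)^2+1$. Both numbers exceed $P^8$ and are congruent to $1$ modulo $P$, so both give admissible tuples. They are relatively prime, since $4d'-d''=3$ and $3$ divides $t$. Put $Z=4d''\le(d')^2$. If neither number were good, the conductor of the $Z$-exceptional character would divide $\gcd(4d',4d'')=4$, which is impossible for large $m$. We choose $d\in\{d',d''\}$ by tossing a coin.

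In case (2), let $S$ be the set of the first $4m$ odd primes, and let $Y=\prod_{\ell\in S}\ell^8$. By sampling integers and testing them, choose $q$ uniformly among the primes congruent to $7$ modulo $8$ in $(Y,2Y]$, and set $d=-q$. Every $\ell\in S$ is $O(\log Y)$. By the Siegel--Walfisz theorem \cite[Ch. 22]{Dav} for the modulus $8\ell$, the prime $\ell$ is split with probability $\frac12+o(1)$, uniformly in $\ell$. The number of split primes in $S$ is at most $4m$ and has mean $(2+o(1))m$, so it is at least $m$ with probability at least $\frac13-o(1)$. In that event any $m$ of them give an admissible tuple. Now put $Z=8Y$. For large $m$, the conductor of the $Z$-exceptional character does not divide $4$, so it divides $4q$ for at most one prime $q$. Thus $d$ is good with probability $1-o(1)$.

In case (3), let $\ell_1,\dots,\ell_m$ be the first $m$ primes congruent to $1$ modulo $4$, and let $e$ be the least integer with $9^e>P^8$. The tuple with $d=-9^e$ is admissible. A real primitive character whose conductor divides $4d$ has conductor $1$, $3$, $4$, or $12$, whence $d$ is good for large $m$. \qed

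\medskip\noindent\textbf{Proof of Corollary \ref{c1}.}
Truncating the reduction, we get a polynomial time algorithm that either returns an equivalent instance or reports failure, the latter with probability at most $1/2$. This gives the statement on BQP. If the problem is in coNP, then a successful sequence of coin tosses, followed by a certificate for the resulting equation, certifies that an instance of one-in-three satisfiability has no solution. Hence $\mathrm{NP}=\mathrm{coNP}$. Under the hypothesis on circuits, there is a polynomial time generator with seeds of logarithmic length that fools circuits of any given polynomial size \cite{IW}. Some seed then gives a successful run, and we can try them all. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{t3}.}
Take $d=-9^e$ and $n$ from case (3) above. One more application of Lemma \ref{sample}, with $a=1$, gives a prime $q=u^2+9^ev^2$ that does not divide $6n$. Since $q\equiv1\pmod4$, the curves $y^2=x^3+cx$ with $c\in\F_q^*$ are ordinary and have endomorphism ring $\Z[i]$. Twisting multiplies the Frobenius endomorphism by an arbitrary unit, so one of these curves, say $E$, has Frobenius $u\pm3^evi$. This endomorphism acts as a scalar on $E[3^e]$. Therefore, the quotient of $E$ by any subgroup whose order divides $3^e$ is defined over $\F_q$.

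Say that a curve has level $s$ if its endomorphism ring is $\Z+3^s\Z[i]$. As $3$ is inert in $\Z[i]$, all $3$-isogenies from level $0$ lead to level $1$. From a curve of level $s\ge1$, one of them leads to level $s-1$ and the other three lead to level $s+1$ \cite[Ch. 4]{Koh}. Set $j_0=1728$. For $0\le s<e$, choose a root $j_{s+1}$ of $\Phi_3(j_s,X)$, different from $j_{s-1}$ if $s\ge1$. These roots lie in $\F_q$ by the preceding paragraph, and they can be found in expected polynomial time. By induction $j_s$ has level $s$, so a curve with invariant $j=j_e$ has endomorphism ring $\Z[\sqrt d]$. It has an endomorphism of degree $n$ if and only if \eqref{pell} is solvable. Since $n$ is square free and prime to $q$, every isogeny of degree $n$ is separable with cyclic kernel, so this happens if and only if $\Phi_n(j,j)=0$. \qed

\section{Local computations via cross ratio}

We now construct a family of equations whose proper solutions are known, and whose parameters can be prescribed modulo many primes at once. Let $w$ and $s$ be positive even integers, and set
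$$v=w^2+1,\qquad N=ws+1,\qquad a=\frac{w+sv}2,\qquad \Delta=a^2+N.$$
These numbers satisfy $2a=wN+s$ and $2aw+1=vN$. In particular $1<N<a$, so $\Delta$ is not a square. In the ring $\Z[\sqrt\Delta]$ we define
$$\alpha=a+\sqrt\Delta,\qquad \varepsilon=v\alpha+w.$$
Then $\Nm(\alpha)=-N$ and $\Nm(\varepsilon)=v(2aw-vN)+w^2=-1$. For $j\in\Z$ we write $\alpha\varepsilon^j=X_j+Y_j\sqrt\Delta$.

\begin{lemma}\label{solutions}
The solutions of $X^2-\Delta Y^2=N$ in relatively prime integers are exactly the pairs $(\pm X_j,\pm Y_j)$, where $j$ is odd and the signs are independent.
\end{lemma}

\begin{proof}
These pairs are proper solutions, since $\varepsilon$ is a unit of norm $-1$ and no rational prime divides $\alpha$. For the converse, the relations $2a=wN+s$ and $0<s<N$ show that the complete quotients following $\sqrt\Delta$ in its continued fraction are
$$\frac{a+\sqrt\Delta}N,\qquad\frac{a-s+\sqrt\Delta}N,\qquad a+\sqrt\Delta,$$
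so that $\sqrt\Delta=[a;\overline{w,w,2a}]$. If $x_h/y_h$ is the $h$-th convergent, put $\gamma_h=x_h+y_h\sqrt\Delta$. Starting from $\gamma_{-1}=1$ and $\gamma_0=\alpha$, the usual recursion gives
$$\gamma_1=w\alpha+1=-\bar\alpha\varepsilon,\qquad\gamma_2=w\gamma_1+\alpha=\varepsilon,\qquad\gamma_3=2a\varepsilon+\gamma_1=\alpha\varepsilon.$$
By periodicity, $\gamma_{h+3}=\varepsilon\gamma_h$ for all $h\ge-1$.

Let $(X,Y)$ be a proper solution. As $N>1$, neither coordinate is zero, and we can assume that both are positive. Since $N<\sqrt\Delta$, Legendre's criterion shows that $X+Y\sqrt\Delta$ is one of the $\gamma_h$. Comparing norms, it is either $\alpha\varepsilon^j$ or $-\bar\alpha\varepsilon^j$, with $j$ odd. In the second case its conjugate is $\alpha\varepsilon^{-j}$, because $\bar\varepsilon=-\varepsilon^{-1}$.
\end{proof}

A prime $p$ fails to divide $Y_j$ precisely when the order generated by $\alpha\varepsilon^j$ is optimally embedded, at $p$, in the endomorphism ring of the lattice $\Z[\sqrt\Delta]$. At a split prime this is governed by a cross ratio, the invariant used by M. Arenas, L. Arenas-Carmona, and J. Contreras to count optimal embeddings of split orders \cite[\S5, \S6]{AAC}. We need it only modulo $p$, where a direct computation suffices. The parameter $w$ fixes the cross ratio, and $s$ then fixes the eigenvalues of $\varepsilon$.

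\begin{lemma}\label{local}
Let $M$ be a positive integer, let $c$ be an odd integer, and let $p\equiv1\pmod{4M}$ be a prime. There are residues $w_p,s_p\in\F_p$, computable from $c$ modulo $2M$ in time polynomial in $p$, such that whenever $w\equiv w_p$ and $s\equiv s_p$ modulo $p$, we have
$$p\mid Y_j\quad\Longleftrightarrow\quad j\equiv c\pmod{2M}.$$
\end{lemma}

\begin{proof}
Choose $z\in\F_p^*$ of order $2M$. Note that no odd power of $z$ equals $1$. Both $z$ and $-1$ are squares, so there is $\lambda\in\F_p^*$ with $\lambda^2=-z$. Put $\mu=-\lambda^{-1}$. Then $\lambda/\mu=z$, and in particular $\lambda\neq\mu$. Define
$$w_p=\frac{z^c\lambda-\mu}{z^c-1}.$$
Then $z^c(\lambda-w_p)=\mu-w_p$, and neither side vanishes, since $\lambda\neq\mu$. In other words, the cross ratio $[\lambda,\mu;w_p,\infty]$ equals $z^{-c}$. From $\lambda^2=-z$, $\mu^2=-z^{-1}$, and $\lambda\mu=-1$, we obtain
$$v_p:=w_p^2+1=\frac{(1-z)(z^{2c+1}-1)}{z(z^c-1)^2}\neq0.$$
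We can therefore define $s_p$ by the equation $v_p^2s_p+(v_p+2)w_p=\lambda+\mu$.

Now let $w$ and $s$ reduce to $w_p$ and $s_p$. Write $\varepsilon=u+v\sqrt\Delta$, where $2u=2av+2w=v^2s+(v+2)w$. In $\F_p$ we have $2u=\lambda+\mu$, whence
$$4v^2\Delta=4u^2+4=(\lambda-\mu)^2.$$
Thus $\delta=(\lambda-\mu)/(2v_p)$ is a non-zero square root of $\Delta$. The homomorphism $\Z[\sqrt\Delta]\to\F_p$ sending $\sqrt\Delta$ to $\delta$ maps $\varepsilon$ to $\lambda$ and $\bar\varepsilon$ to $\mu$. Since $v\alpha=\varepsilon-w$, we conclude that
$$2v_p\delta\,Y_j=\lambda^j(\lambda-w_p)-\mu^j(\mu-w_p)=\mu^j(\mu-w_p)(z^{j-c}-1)$$
in $\F_p$. The result follows.
\end{proof}

\section{Encoding colorings via powers of a unit}

We reduce from graph $3$-colorability, through a system of incongruences with small moduli. This use of the Chinese remainder theorem is due to L. Stockmeyer and A. Meyer \cite{SM}. It was applied to zeros of linear recurrences of unbounded order by V. Blondel and N. Portier \cite{BP}. Lemma \ref{local} allows us to work with the single recurrence $(Y_j)$, which has order two.

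\medskip\noindent\textbf{Proof of Theorem \ref{t2}.}
Equation \eqref{pell} has a proper solution if and only if there is an integer $b$, with $0\le b<n$ and $b^2\equiv d\pmod n$, such that the form
$$nx^2+2bxy+\frac{b^2-d}n\,y^2$$
is equivalent to $x^2-dy^2$. The equivalence of two binary forms has certificates that can be checked in polynomial time \cite[Thm. 7.1]{Lag}, so the problem is in NP.

Consider a graph with vertices $1,\dots,k$ and at least one edge, and let $r_1,\dots,r_k$ be the first $k$ odd primes. An integer $i$ defines a coloring, in which the color of the vertex $\nu$ is the minimum of $2$ and the least non-negative residue of $i$ modulo $r_\nu$. Every coloring with the colors $0,1,2$ arises in this way. For each edge $\{\nu,\nu'\}$, list the residue classes modulo $r_\nu r_{\nu'}$ that give the same color to both ends. We obtain a list of classes $b_h\bmod M_h$, for $h=1,\dots,L$, where $L$ and all $M_h$ are bounded by a polynomial in $k$. The graph is $3$-colorable if and only if some integer $i$ satisfies
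\begin{equation}\label{incong}
i\not\equiv b_h\pmod{M_h}\qquad(h=1,\dots,L).
\end{equation}

Let $R$ be the least prime exceeding $L$ and every $4M_h$. Let $p_h$ be the least prime with $p_h\equiv1\pmod{4M_h}$ and $p_h\equiv h\pmod R$. These primes are distinct. By Linnik's theorem, the least prime in a reduced residue class is at most a fixed power of the modulus \cite[Ch. 18]{IK}. Hence every $p_h$ is bounded by a polynomial in $k$, and it can be found by exhaustive search. Set $f=p_1\cdots p_L$.

Apply Lemma \ref{local} with $M=M_h$, $c=2b_h+1$, and $p=p_h$, for each $h$. As $f$ is odd, we can compute positive even integers $w,s\le2f$ having all the prescribed residues. Define $N$ and $\Delta$ as in \S4, and output
$$d=\Delta f^2,\qquad n=Nf^2.$$
The whole construction takes deterministic polynomial time, and $d$ is a positive non-square.

If $x^2-dy^2=n$, then $f^2$ divides $x^2$. The solutions are therefore the pairs $(fX,y)$ with $X^2-\Delta y^2=N$. Such a solution is proper if and only if $\gcd(X,y)=1$ and no $p_h$ divides $y$. By Lemma \ref{solutions}, a proper solution exists if and only if there is an odd integer $j=2i+1$ such that no $p_h$ divides $Y_j$. By Lemma \ref{local}, this means that $2i+1\not\equiv2b_h+1\pmod{2M_h}$ for every $h$, which is condition \eqref{incong}. \qed

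\end{document}
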